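\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\br}{\mathbb{R}}
\newcommand{\bz}{\mathbb{Z}}
\newcommand{\bn}{\mathbb{N}}
\newcommand{\bc}{\mathbb{C}}
\newcommand{\bt}{\mathbb{T}}
\newcommand{\Ex}{\mathbb{E}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\ee}{\mathbf{e}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\diam}{\operatorname{diam}}

\begin{document}
\title[Fourier frames on self-similar sets]{Fourier frames on almost every self-similar Cantor set}
\author{Claude}
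\date{Autonomous unpublished manuscript}

\begin{abstract}
The Hausdorff measure on the middle third Cantor set was recently shown to have no frame of exponentials. We prove that this behavior is exceptional. For Lebesgue almost every choice of contraction ratios and translations that gives disjoint pieces, the Hausdorff measure on the resulting self-similar subset of the line has a Fourier frame. An explicit algebraic independence condition is sufficient, and the result also holds for orientation preserving similarities of the plane and for homotheties of $\br^d$. We also find new exceptions: Cantor measures whose base is a quadratic unit have no Fourier frame.
\end{abstract}
\maketitle \tableofcontents

\section{Introduction}

The middle third Cantor measure has no orthonormal basis of exponentials \cite{JP98}, and Strichartz \cite{Str00} asked whether it has a frame of exponentials. Two facts are now known.
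\begin{enumerate}
\item Dutkay, Han and Weber \cite{DHW11} showed that this measure, like every invariant measure of an integral affine system, has Riesz sequences of exponentials of positive Beurling dimension. Dutkay, Emami and Lai \cite{DEL21} reached the largest possible dimension.
\item De Dios Pont, Liehr and Taylor \cite{DLT26}, and independently Fu, Song and Wang \cite{FSW26}, showed that it nevertheless has no frame of exponentials.
\end{enumerate}
After (2), one might expect that frames on self-similar sets, like orthonormal bases, require arithmetic coincidences. We prove that the absence of such coincidences is enough to produce a frame. For example, the Cantor set generated by $x\mapsto r_1x$ and $x\mapsto r_2x+1-r_2$, where $r_1,r_2>0$ and $r_1+r_2<1$, carries a Fourier frame whenever $r_1$ and $r_2$ are algebraically independent.

Frames go back to the work of Duffin and Schaeffer \cite{DS52} on nonharmonic Fourier series. We write $e_\lambda(x):=e^{2\pi i\lambda\cdot x}$.

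\begin{definition}
Let $\mu$ be a Borel probability measure on $\br^d$. A countable set $\Lambda\subset\br^d$ is a \emph{frame spectrum} for $\mu$, and $\{e_\lambda:\lambda\in\Lambda\}$ is a \emph{Fourier frame}, if there are constants $0<A\le B<\infty$ with
\[
A\|f\|^2\le\sum_{\lambda\in\Lambda}|\langle f,e_\lambda\rangle|^2\le B\|f\|^2,\quad(f\in L^2(\mu)).
\]
If these inequalities hold with $\sum_\lambda c_\lambda|\langle f,e_\lambda\rangle|^2$ in the middle, for some $c_\lambda>0$, we speak of a \emph{weighted Fourier frame} (see \cite{DHW14}).
\end{definition}

The weights can be removed. The next statement is a special case of the discretization theorem of Freeman and Speegle \cite{FS19}, which rests on the solution of the Kadison--Singer problem \cite{MSS15}.

\begin{theorem}\label{thfs}
Let $(x_n)$ be unit vectors in a separable Hilbert space, and suppose that $(\sqrt{c_n}\,x_n)$ is a frame for some $c_n>0$. Then some sequence chosen from the $x_n$, with repetitions allowed, is a frame.
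\end{theorem}

A unit vector occurs at most $B$ times in a frame with upper bound $B$, so the repetitions can be deleted. Hence a measure with a weighted Fourier frame has a frame spectrum.

\begin{definition}\label{defifs}
Let $N\ge2$ and let
\[
\tau_i(x)=A_ix+b_i,\quad(x\in\br^d,\ 1\le i\le N)
\]
be similarities with ratios $r_i\in(0,1)$ and commuting linear parts $A_i$. The attractor is the nonempty compact set $K=\bigcup_i\tau_i(K)$. The system is \emph{separated} if the sets $\tau_i(K)$ are disjoint. In that case let $\sum_ir_i^s=1$ and $p_i:=r_i^s$, and let $\mu$ be the restriction to $K$ of the Hausdorff measure $\cH^s$, normalized to have mass one.
\end{definition}

By \cite{Hut81}, $\mu=\sum_ip_i\,\mu\circ\tau_i^{-1}$, and $\mu(B(x,\rho))$ is comparable to $\rho^s$ for $x\in K$ and $0<\rho\le1$.

\begin{definition}\label{defind}
Let $z_i$ be the fixed point of $\tau_i$. The system is \emph{independent} if
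\[
\sum_{i=1}^NP_i(A_1,\dots,A_N)z_i\ne0
\]
whenever $P_1,\dots,P_N\in\bz[X_1,\dots,X_N]$ are not all zero and $\sum_iP_i=0$.
\end{definition}

Earlier work has concentrated on maps with a common linear part. Hadamard triples give orthonormal bases \cite{DHL19}, and Lai and Wang \cite{LW17} constructed non-spectral measures with Fourier frames by changing the scale and the digits from one level to the next. Frames are ruled out by unequal probabilities \cite{DL14}, by a divisibility obstruction \cite{FW26} and by overlaps \cite{WT26,Wan26}. For unequal ratios the Fourier transform of $\mu$ is no longer an infinite product of scalar masks, and these methods do not apply. Mao and Wu \cite[Question 6.2]{MW26} raise the frame problem for two such systems. We know of no earlier example of a singular self-similar measure with multiplicatively independent ratios that has a Fourier frame. Our purpose is to show that almost all of the measures in Definition \ref{defifs} on the line have one.

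\section{Frame Spectra for Independent Systems}

The following is the main result of the paper.

\begin{theorem}\label{thmain}
If the system $\tau_1,\dots,\tau_N$ is separated and independent, then the Hausdorff measure $\mu$ on its attractor has a frame spectrum.
\end{theorem}

\begin{corollary}\label{corae}
Fix $N\ge2$ and consider the $N$-tuples of contracting similarities of $\br$, of orientation preserving contracting similarities of $\br^2$, or of contracting homotheties of $\br^d$. In each case, outside a Lebesgue null and meager set of parameters, the Hausdorff measure on the attractor of every separated system has a frame spectrum.
\end{corollary}

\begin{proof}
Here the $A_i$ are real or complex scalars, and we may use $(A_i,z_i)$ as parameters. For each of the countably many tuples $(P_i)$, the sum in Definition \ref{defind} is a nonzero polynomial in the parameters. Its zero set is closed and null.
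\end{proof}

For a separated pair of maps on the line, independence just says that $A_1$ and $A_2$ are algebraically independent. By the Lindemann--Weierstrass theorem, the ratios $e^{-1}$ and $e^{-\sqrt2}$ give an explicit example.

We prove Theorem \ref{thmain} through a sequence of lemmas. The system is fixed from now on, and $c,C$ denote positive constants that depend only on it. After relabeling and translating, we may assume that $r_N$ is the smallest ratio and that $b_N=z_N=0$. Write $A^v:=A_1^{v_1}\cdots A_N^{v_N}$. Since $b_i=(I-A_i)z_i$, independence implies that
\begin{equation}\label{eqind}
\text{the vectors }A^vb_i\ (v\in\bz^N,\ i<N)\text{ are linearly independent over }\mathbb Q.
\end{equation}

We identify a point $x\in K$ with its address $x_1x_2\dots$, whose digits are independent with law $p=(p_i)$ under $\mu$. Its prefix of length $n$ is $x|n$. For a word $w=w_1\dots w_n$ let $\tau_w:=\tau_{w_1}\cdots\tau_{w_n}$, $K_w:=\tau_w(K)$ and $b_w:=\tau_w(0)$. Let $r_w$ be the ratio of $\tau_w$ and $p_w:=\mu(K_w)$.

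Let $[w]\in\bn_0^N$ record how many times each digit occurs in $w$. We call the elements $v\in\bn_0^N$ \emph{vertices}, and $|v|:=\sum v_i$ is the \emph{level} of $v$. An address is then a lattice path, which uses the \emph{edge} $(v,i)$ if it moves from $v$ to $v+\ee_i$. Since the $A_i$ commute,
\begin{equation}\label{eqbw}
\tau_w(x)=A^{[w]}x+b_w,\qquad b_w=\sum_{(v,i)\text{ used by }w}A^vb_i .
\end{equation}
A function of vertices is applied to a word $w$ by evaluating it at $[w]$.

Put $H_i:=\log(1/p_i)$, with extreme values $H_{\min}$ and $H_{\max}=H_N$, and let $\kappa:=\sum p_iH_i$. The \emph{height} of a vertex is $H(v):=\sum v_iH_i$, so that $p_w=e^{-H(w)}$. Let $\cW(h)$ be the set of words of height at least $h$ whose proper prefixes all have height less than $h$. Their cylinders partition $K$, and their heights lie in $[h,h+H_N)$.

\begin{definition}
A \emph{phase function} is a function on $K$ of the form
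\[
E(x)=\prod_{(v,i)\text{ used by }x}\varepsilon(v,i),
\]
where $|\varepsilon(v,i)|=1$, and $\varepsilon(v,i)=1$ for all but finitely many edges.
\end{definition}

The proof has two parts. Lemmas \ref{lemrigid}--\ref{lemcone} show that phase functions can be used in place of exponentials. The remaining lemmas construct a weighted frame of phase functions.

We first determine how $K$ meets its translates. The next lemma, and the finiteness argument after it, are variants of results of Elekes, Keleti and M\'ath\'e \cite{EKM10}. Fix $\delta>0$ smaller than the distances between the sets $K_i$. Then every point of $K\setminus K_w$ is at distance more than $\delta r_w$ from $K_w$.

\begin{lemma}\label{lemrigid}
Every affine map $g$ sufficiently close to the identity satisfies
\[
\mu\{x:g(x)\notin K\}\ge c\,\mu\{x:g(x)\ne x\}.
\]
\end{lemma}

\begin{proof}
Let $x\in K$ with $g(x)\neq x$, and let $w$ be the longest prefix of $x$ with $\|g(x)-x\|\le\delta r_w/2$. The vector $a:=A^{-[w]}(g(x)-x)$ satisfies $r_N\delta/2\le\|a\|\le\delta/2$. If $z\in K$ lies within $\|a\|/2$ of a point of $K$ at which $z\cdot a$ is maximal, then $z+a$ is at distance at least $\|a\|/2$ from $K$. These $z$ form a set of measure at least $c$.

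Let $M$ be the linear part of $g$. For $z\in K$, the point $\tau_w^{-1}g\tau_w(z)$ differs from $z+a$ by at most $\|M-I\|\diam K$, which we may assume to be less than $r_N\delta/8$. So for $z$ as above, $g(\tau_wz)$ is outside $K_w$ but within $\delta r_w$ of it, hence outside $K$. Thus $g$ moves a proportion at least $c$ of $K_w$ out of $K$. The cylinders obtained in this way cover $\{x\in K:g(x)\ne x\}$, and the maximal ones are disjoint.
\end{proof}

For $h>0$, let $G_h$ be the additive group generated by the vectors $A^vb_i$ with $v\in\bn_0^N$, $H(v)<h$ and $i<N$. By \eqref{eqind}, they form a basis of $G_h$.

\begin{lemma}\label{lemoverlap}
Let $\gamma\in G_h$. For $\mu$-almost every $x\in K\cap(K+\gamma)$ there are $w,w'\in\cW(h)$ and $z\in K$ such that $[w]=[w']$, $x=\tau_w(z)$ and $x-\gamma=\tau_{w'}(z)$.
\end{lemma}

\begin{proof}
By the differentiation theorem for $\cH^s$ restricted to $K\cup(K+\gamma)$, we may assume that
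\begin{equation}\label{eqdens}
\cH^s\big((K\triangle(K+\gamma))\cap B(x,\rho)\big)=o(\rho^s),\quad(\rho\to0).
\end{equation}
We may also assume that $x$ has infinitely many digits different from $N$. Put $x':=x-\gamma$. For large $n$, let $n'$ be the largest integer with $\delta r_{x'|n'}\ge(\diam K+\delta)r_{x|n}$, and set
\[
\psi_n(z):=\tau_{x|n}^{-1}\big(\tau_{x'|n'}(z)+\gamma\big).
\]
The ratios of these similarities are bounded above and below, and $\psi_n(K)$ meets $K$. So they form a relatively compact family. Let $K'$ be the $\delta$-neighborhood of $K$. The set $\tau_{x|n}(K')$ meets $K$ only in $K_{x|n}$, and it meets $K+\gamma$ only in $K_{x'|n'}+\gamma$. Hence \eqref{eqdens} gives
\begin{equation}\label{eqzoom}
\cH^s\big((K\triangle\psi_n(K))\cap K'\big)\to0 .
\end{equation}

We claim that there are only finitely many distinct $\psi_n$. Otherwise take a convergent subsequence of distinct maps, and let $g:=\psi_m\psi_n^{-1}$ for consecutive terms of it. Then $g$ tends to the identity, and it maps $K\cap\psi_n(K)$ into $\psi_m(K)\cap K'$. By \eqref{eqzoom}, $\mu\{z:g(z)\notin K\}\to0$, so by Lemma \ref{lemrigid}, $\mu\{z:g(z)\ne z\}\to0$. Eventually $g$ fixes both $\tau_1\tau_N(z)$ and $\tau_N\tau_1(z)$ for some $z$. These points differ by $(I-A_N)b_1$. The linear part of $g$ is $A^v$ for some $v\in\bz^N$, so $(A^v-I)(I-A_N)b_1=0$. By \eqref{eqind}, $v=0$. Then $g$ is the identity, a contradiction.

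Now $b_{x|n}-b_{x'|n'}-\gamma=-A^{[x|n]}\psi_n(0)$, and $\psi_n(0)$ takes finitely many values in the span of the vectors \eqref{eqind}. So the right side involves only vectors $A^vb_i$ with $|v|\ge n-O(1)$. Let $n\to\infty$ and compare coefficients using \eqref{eqbw}. We find that $x$ and $x'$ use the same edges $(v,i)$ with $H(v)\ge h$ and $i<N$.

From the first of these edges on, the two paths coincide. Let $w,w'\in\cW(h)$ be the prefixes of $x,x'$. Both paths reach that edge from $[w]$ and $[w']$ by steps $\ee_N$, so $[w]-[w']$ is an integer multiple of $\ee_N$. Since $|H(w)-H(w')|<H_N$, we get $[w]=[w']$, and the remaining digits agree.
\end{proof}

Write $g\otimes g$ for the operator $f\mapsto\langle f,g\rangle g$ on $L^2(\mu)$. Let $\cC$ be the closure in operator norm of the set of finite sums $\sum c_\lambda\,e_\lambda\otimes e_\lambda$ with $c_\lambda\ge0$. The first step in the next proof is a form of Strichartz's fractal Plancherel theorem \cite{Str90}.

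\begin{lemma}\label{lemcone}
If $E$ is a phase function, then $E\otimes E\in\cC$.
\end{lemma}

\begin{proof}
Let $\cC^*$ be the weak$^*$ closure of $\cC$ in the bounded operators. On the Banach space of compact operators, the weak$^*$ topology restricts to the weak topology. Since $\cC$ is convex and norm closed, every compact operator in $\cC^*$ lies in $\cC$. So it is enough to show that $E\otimes E\in\cC^*$. Note that $\cC^*$ contains the weak operator limits of its bounded sequences.

Let $\phi\ge0$ be a smooth, even, compactly supported function with $\phi(0)>0$ and $\widehat\phi\ge0$. For $R\ge1$ and $\gamma\in\br^d$ put
\[
T_{R,\gamma}f(x):=R^s\int\phi(R(x-\gamma-z))f(z)\,d\mu(z),\qquad\varrho_R:=T_{R,0}1 .
\]
The functions $\varrho_R$ are uniformly bounded on $\br^d$ and uniformly bounded below on $K$. By Schur's test, the operators $T_{R,\gamma}$ are uniformly bounded. Choose a sequence $R\to\infty$ along which $\varrho_R$ has a weak$^*$ limit $\varrho$ in $L^\infty(\mu)$. A permutation of the first $n$ digits acts as a translation on each cylinder of length $n$, so it preserves $\varrho_R$ for large $R$. By the Hewitt--Savage law, $\varrho$ is a positive constant.

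For continuous $f$ we have $T_{R,\gamma}f(x)=f(x-\gamma)\varrho_R(x-\gamma)+o(1)$, uniformly on $K$. This tends to $0$ if $x-\gamma\notin K$. Since $\cH^s$ is translation invariant, it follows that $T_{R,\gamma}$ converges weakly to $\varrho U_\gamma$, where
\[
U_\gamma f(x):=\one_K(x-\gamma)f(x-\gamma).
\]
If $P(\xi)=\sum_\gamma a_\gamma e^{-2\pi i\gamma\cdot\xi}$ is a nonnegative trigonometric polynomial, then
\[
\sum_\gamma a_\gamma T_{R,\gamma}=R^{s-d}\int\widehat\phi(\xi/R)P(\xi)\,e_\xi\otimes e_\xi\,d\xi\in\cC .
\]
Therefore $\sum_\gamma a_\gamma U_\gamma\in\cC^*$.

We may assume that $\varepsilon(v,N)=1$ for all $v$. Indeed, put $g(v):=\prod_{n\ge0}\varepsilon(v+n\ee_N,N)$ and replace $\varepsilon(v,i)$ by $\varepsilon(v,i)g(v+\ee_i)/g(v)$. This only multiplies $E$ by a unimodular constant.

Let $h$ be so large that $\varepsilon(v,i)=1$ for $H(v)\ge h$. Let $\chi$ be the character of $G_h$ with $\chi(A^vb_i)=\varepsilon(v,i)$. By \eqref{eqbw}, $E=\chi(b_w)$ on $K_w$ for $w\in\cW(h)$. For $\gamma=\sum n_{v,i}A^vb_i\in G_h$ take
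\[
a_\gamma:=\chi(\gamma)\prod_{v,i}(1-|n_{v,i}|/M)_+ ,
\]
so that $P$ is a product of Fej\'er kernels. By Lemma \ref{lemoverlap}, only finitely many $U_\gamma$ with $\gamma\in G_h$ are nonzero. Letting $M\to\infty$ and using that lemma again, we obtain
\begin{equation}\label{eqsh}
\sum_{\gamma\in G_h}\chi(\gamma)U_\gamma=E\Big(\sum_vn_v\Pi_v\Big)\overline E\in\cC^* .
\end{equation}
Here $E$ acts by multiplication, and $n_v$ is the number of $w\in\cW(h)$ with $[w]=v$. The operator $\Pi_v$ is the orthogonal projection onto the functions $f$ that are supported on these cylinders and for which $f\circ\tau_w$ does not depend on $w$.

Let $\pi(v):=n_ve^{-H(v)}$ be the total measure of these cylinders. The usual bound for multinomial probabilities gives $\pi(v)\le Ch^{-(N-1)/2}$. By Kolmogorov's inequality, at least half of the mass of $\pi$ lies within $C\sqrt h$ of $hp/\kappa$. On the support of $\pi$ the coordinate $v_N$ is determined by the others, so this mass is carried by at most $Ch^{(N-1)/2}$ vertices. Hence $\sum_v\pi(v)^2\ge ch^{-(N-1)/2}$. The operators
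\[
B_h:=e^{-h}h^{(N-1)/2}\sum_vn_v\Pi_v
\]
thus satisfy $\|B_h\|\le C$ and $\langle B_h1,1\rangle\ge c$. Let $B_\infty$ be a weak limit along a sequence $h\to\infty$. Functions in the range of $B_h$ are invariant under permutations of the first $n$ digits when $nH_{\max}<h$. By the Hewitt--Savage law, the range of $B_\infty$ consists of constants. As $B_\infty$ is self-adjoint, it is a positive multiple of $1\otimes1$. Now \eqref{eqsh} gives $E\otimes E\in\cC^*$.
\end{proof}

We turn to the construction of a frame of phase functions. As in the Golay--Rudin--Shapiro construction \cite{Rud59}, we use an exact quadratic identity to keep certain sums of constant size.

\begin{lemma}\label{lemrs}
Let $q_1,\dots,q_N>0$ have sum $1$. There is a random vector $\omega\in\bc^N$, taking finitely many values, such that
\[
\sum_n\omega_n=1,\qquad|\omega_n|^2=q_n,\qquad\Ex\,\omega_n=q_n,\qquad\Ex\,\omega_n\overline{\omega_m}=0\quad(n\ne m).
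\]
\end{lemma}

\begin{proof}
Put $s_1=u_1:=\sqrt{q_1}$. With independent fair signs, define $u_n:=\pm i\sqrt{q_n}\,s_{n-1}/|s_{n-1}|$ and $s_n:=s_{n-1}+u_n$. Then $|s_n|^2=q_1+\dots+q_n$, and $\Ex\,u_n\overline{u_m}=0$ for $m<n$. Take $\omega_n:=u_n/s_N$. Finally, $\Ex\,\omega_n=\sum_m\Ex\,\omega_n\overline{\omega_m}=q_n$.
\end{proof}

Let $Q_h$ be the conditional expectation onto the cylinders of $\cW(h)$, and let $h_j:=j^8$. Every $f\in L^2(\mu)$ has the orthogonal decomposition
\[
f=\sum_{j\ge0}f_j,\qquad f_0:=Q_0f,\qquad f_j:=(Q_{h_j}-Q_{h_{j-1}})f .
\]
For each large $j$ we construct random phase functions that detect $f_j$ and almost ignore $f_i$ when $i$ is far from $j$. In what follows $j$ is sufficiently large, constants do not depend on $j$, and
\[
W:=j^7,\qquad\sigma:=j^6,\qquad\ell:=\lceil4h_j/H_{\min}\rceil,\qquad C_0:=9\kappa/H_{\min}.
\]
A pair of integers $(h,k)$ is \emph{admissible} if
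\[
h_j+\sigma<h\le h_j+2\sigma,\qquad h_j/(2H_{\max})\le k\le2h_j/H_{\min}.
\]
There are at most $Cj^2\sigma^2$ admissible pairs, and sums over $h$ and $k$ run over these values. For such a pair and $|v|\le\ell$, define
\begin{gather*}
D(v):=H(v)-h_j+C_0W-\kappa(|v|-k),\\
y(v):=\sum_{|u|=\ell-|v|}p_u\,e^{-|D(v+[u])|/\sigma}.
\end{gather*}
These functions depend on $k$ but not on $h$. The function $y$ is a slowly varying cutoff to a band that runs in the direction of typical paths.

\begin{lemma}\label{lemy}
The function $y$ has the following properties.
\begin{enumerate}
\item For $|v|<\ell$, $y(v)=\sum_ip_iy(v+\ee_i)$ and $y(v+\ee_i)=(1+O(1/\sigma))y(v)$.
\item $ce^{-|D(v)|/\sigma}\le y(v)\le Ce^{-|D(v)|/\sigma}$. Also $e^{-Cj^2}\le y(v)\le1$ and $\sum_ky(v)\le C\sigma$.
\item Let $u$ be a random word whose digits are drawn independently with law $p$, up to a stopping time bounded by $\ell-|v|$. Then $y(v+[u])$ has mean $y(v)$ and variance at most $Cj^{-4}y(v)^2$.
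\end{enumerate}
\end{lemma}

\begin{proof}
The first identity holds by definition. Together with $y(v+\ee_i)\le e^{H_{\max}/\sigma}y(v+\ee_{i'})$, it gives (1).

The increment $S:=D(v+[u])-D(v)$ in the definition of $y$ is a sum of at most $\ell\le\sigma^2$ independent bounded variables with mean zero. So $\Ex\,e^{|S|/\sigma}\le C$, and $\Ex\,e^{-|S|/\sigma}\ge1/C$ by Jensen's inequality. This gives (2), because $|D|\le Cj^8$ and $D(v)$ runs through an arithmetic progression of step $\kappa$ as $k$ varies.

By (1), $y$ is a martingale along the random path, and each step multiplies its second moment by at most $1+C/\sigma^2$. Since $\ell/\sigma^2\le Cj^{-4}$, we get (3).
\end{proof}

For $|v|\le\ell$ put
\[
F(v):=\min\{1,e^{H(v)-h}y(v)\},\qquad\tilde y(v):=e^{h-H(v)}F(v)=\min\{y(v),e^{h-H(v)}\}.
\]
By Lemma \ref{lemy}, $F=1$ on level $\ell$, and we set $F:=1$ on the later levels. Along each edge, $e^{H-h}y$ grows by a factor between $e^{H_{\min}/2}$ and $2e^{H_{\max}}$. In particular $F$ is nondecreasing along paths. Let
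\[
\cR:=\{v:|v|\ge k,\ F(v+\ee_i)<1\text{ for all }i\}.
\]

\begin{definition}\label{defE}
For $|v|\ge k$ we choose numbers $\omega_i(v)$ with
\begin{equation}\label{eqom}
\sum_i\omega_i(v)=1,\qquad|\omega_i(v)|=a_i(v):=p_i\sqrt{F(v+\ee_i)/F(v)},
\end{equation}
according to three cases.
\begin{enumerate}
\item If $v\in\cR$, then $q_i(v):=a_i(v)^2=p_iy(v+\ee_i)/y(v)$ has sum $1$. We take the random vector of Lemma \ref{lemrs}, independently for different $v$.
\item If $F(v)=1$, we take $\omega_i(v):=p_i$.
\item Otherwise we fix any nonrandom solution of \eqref{eqom}. One exists because $\sum a_i^2\le1\le\sum a_i$, and the modulus of a sum of numbers with moduli $a_i$ takes every value between $(\sum a_i^2)^{1/2}$ and $\sum a_i$.
\end{enumerate}
Let $\theta=(\theta_{n,i})$, for $0\le n<k$ and $1\le i\le N$, be independent uniform points of the unit circle $\bt$, independent of the $\omega_i(v)$. Let $E$ be the random phase function with
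\[
\varepsilon(v,i):=\theta_{|v|,i}\quad(|v|<k),\qquad\varepsilon(v,i):=\omega_i(v)/a_i(v)\quad(|v|\ge k),
\]
and put $X(f):=e^{h/2}\int fE\,d\mu$.
\end{definition}

Call a word \emph{terminal} if it is the shortest prefix of an address that has length at least $k$ and ends outside $\cR$. A path never enters $\cR$ after a terminal word. The definitions and Lemma \ref{lemy} show that, for terminal $w$,
\begin{gather}
F(w)\ge c,\qquad H(w)\ge h-H_{\max}>h_j, \label{eqt1}\\
F(w)<1,\quad\tilde y(w)=y(w),\quad H(w)\le h+Cj^2\le h_j+3\sigma\qquad\text{if }|w|>k. \label{eqt2}
\end{gather}
Let $f^*$ be the conditional expectation of $f$ onto the terminal cylinders. Let $Y$ be the function equal to $\tilde y(w)$ on each terminal cylinder $K_w$.

Write $\varepsilon(w)$ for the product of the phases along $w$, and $\omega_v(u)$ for the product of the numbers $\omega_i$ along the word $u$ started at $v$. By \eqref{eqom}, the $\omega_v(u)$ with $u$ of a given length have sum $1$, and their moduli telescope. Hence the mean of $E$ over $K_w$ is $\varepsilon(w)\sqrt{F(w)}$ whenever $|w|\ge k$. So if $\varphi$ is constant on terminal cylinders, then
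\begin{equation}\label{eqX}
\begin{split}
X(\varphi)&=\sum_{w\text{ terminal}}\sqrt{p_w\tilde y(w)}\,\varepsilon(w)\varphi(w)\\
&=\sum_{|w|=k}\sqrt{p_w\tilde y(w)}\,\varepsilon(w)\sum_{u:\ wu\text{ terminal}}\omega_{[w]}(u)\varphi(wu).
\end{split}
\end{equation}

\begin{lemma}\label{lemorth}
For $\varphi$ constant on terminal cylinders,
\begin{gather}
\Ex|X(\varphi)|^2=\int Y|\varphi|^2\,d\mu,\label{eqiso}\\
\cV(\varphi)^2:=\Ex\Var(X(\varphi)\mid\theta)=\sum_{|w|=k}\min_{a\in\bc}\int_{K_w}Y|\varphi-a|^2\,d\mu.\label{eqvar}
\end{gather}
Moreover, for every $f\in L^2(\mu)$,
\begin{equation}\label{eqerr}
\sigma^{-2}\sum_{h,k}\Ex|X(f-f^*)|^2\le C\sigma^{-1}\|f\|^2 .
\end{equation}
\end{lemma}

\begin{proof}
The variables $\varepsilon(w)$, with $w$ terminal, are orthonormal. Indeed, if two such words differ in their first $k$ digits, this follows by averaging over $\theta$. Otherwise they first separate at a vertex of $\cR$, and that vertex contributes an independent factor of mean zero. This proves \eqref{eqiso}.

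Since $\Ex\,\omega_v(u)=|\omega_v(u)|^2$, the last sum in \eqref{eqX} has variance
\[
\min_{a\in\bc}\sum_u|\omega_{[w]}(u)|^2|\varphi(wu)-a|^2 .
\]
As $p_w\tilde y(w)|\omega_{[w]}(u)|^2=p_{wu}\tilde y(wu)$, we obtain \eqref{eqvar}.

By \eqref{eqt1}, $F$ reaches $1$ within a bounded number $n_0$ of steps after a terminal word $w$. So on $K_w$, the function $E$ is $\varepsilon(w)$ times a nonrandom unimodular function of the next $n_0$ digits. Let $\Delta_wf$ be the martingale difference of $f$ between $K_w$ and its children. Using orthonormality, the Cauchy--Schwarz inequality and $e^hp_w\le Cy(w)$, we get
\[
\Ex|X(f-f^*)|^2\le C\sum_{w\text{ terminal}}y(w)\sum_{|u|<n_0}\|\Delta_{wu}f\|^2 .
\]
Fix $w$, and sum $y(w)$ over the pairs $(h,k)$ for which $w$ is terminal. The pairs with $k=|w|$ contribute at most $\sigma$. If $k<|w|$, then $c\le e^{H(w)-h}y(w)<1$, which leaves a bounded number of $h$ for each $k$. These pairs contribute at most $C\sigma$ by Lemma \ref{lemy}. Since $\sum_w\|\Delta_wf\|^2\le\|f\|^2$, \eqref{eqerr} follows.
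\end{proof}

For $|v|=k$, let $X_v(\varphi)$ be the part of the second line of \eqref{eqX} with $[w]=v$. When $\varphi=1$, it does not depend on the random $\omega_i$. For general $\varphi$, its fluctuations decorrelate over distances of order $\sqrt W$. Put $W':=\lceil(C_0+2)W/\kappa\rceil$.

\begin{lemma}\label{lemdec}
Suppose that $\varphi$ is constant on terminal cylinders and vanishes on those of length greater than $k+W'$. Then for every $\theta$,
\[
\Var(X(\varphi)\mid\theta)\le CW^{(N-1)/2}V(\theta),\qquad V(\theta):=\sum_{|v|=k}\Var(X_v(\varphi)\mid\theta).
\]
\end{lemma}

\begin{proof}
Fix $\theta$. At each vertex $v\in\cR$ independently, place an arrow pointing in direction $i$ with probability $q_i(v)$. For $|v|=k$, let $\pi_v$ be the path that follows the arrows from $v$ until it is outside $\cR$ or has made $W'$ steps. Comparing the factors at each vertex, by Lemma \ref{lemrs}, we see that
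\[
\Ex\,\omega_v(u)\overline{\omega_{v'}(u')}=\mathbb P(\pi_v=u,\ \pi_{v'}=u')
\]
for all possible paths $u,u'$.

Since $\sum_u\omega_v(u)=1$, we can write $X_v-\Ex(X_v\mid\theta)=\sum_u\omega_v(u)\Phi_v(u)$, where $\Phi_v(\pi_v)$ has mean zero. The covariance of $X_v$ and $X_{v'}$ is then $\Ex\,\Phi_v(\pi_v)\overline{\Phi_{v'}(\pi_{v'})}$.

Let $v\ne v'$. This expectation would vanish if the two paths were independent. On pairs of paths that do not meet, the true joint law agrees with the independent one. So it suffices to estimate, under each of the two laws, the contribution of the paths that meet.

If they first meet at step $n$, then the displacement of one of them at that step differs from $np$ by at least $\|v-v'\|/2$. Call such a path deviant. Given $\pi_{v'}$, the path $\pi_v$ follows fresh arrows until they meet. Its steps have mean $p+O(1/\sigma)$, and $W'/\sigma=O(\sqrt W)$. By the maximal form of Azuma's inequality, the conditional probability that they meet with $\pi_v$ deviant is at most
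\[
\eta:=C\exp(-c\|v-v'\|^2/W).
\]
By the Cauchy--Schwarz inequality, this event contributes at most $\sqrt\eta\,\|\Phi_v\|\,\|\Phi_{v'}\|$, where $\|\Phi_v\|^2=\Ex|\Phi_v(\pi_v)|^2=\Var(X_v\mid\theta)$. The same holds with the roles exchanged, and for the independent law. So the covariance is at most $4\sqrt\eta\,\|\Phi_v\|\,\|\Phi_{v'}\|$ in modulus.

A level is a subset of an $(N-1)$-dimensional lattice, so $\sum_{v'}\sqrt\eta\le CW^{(N-1)/2}$. Schur's test completes the proof.
\end{proof}

We now discard the values of $\theta$ that are responsible for detecting the earlier components $f_i$. Let $C_1$ be a positive integer, to be fixed in the next lemma. For $l\ge0$ put
\[
t_l:=2^lC_1W,\qquad\alpha_l:=2^{l/4}t_l^{-1/2}=2^{-l/4}(C_1W)^{-1/2}.
\]
When $t_l\le k$, define
\[
\zeta_{l,i}:=\sum_{k-t_l\le n<k}\theta_{n,i}\overline{\theta_{n,N}},\qquad\Omega_l:=\Big\{\theta:\max_{i<N}|\arg\zeta_{l,i}|>\alpha_l\Big\}.
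\]
Let $\Omega$ be the intersection of these events. Define the seminorms
\[
\cN_j(f)^2:=\sigma^{-2}\sum_{h,k}\Ex\,\one_\Omega|X(f)|^2,\qquad\cN_j^*(f)^2:=\sigma^{-2}\sum_{h,k}\Ex\,\one_\Omega|X(f^*)|^2 .
\]
By \eqref{eqerr},
\begin{equation}\label{eqNN}
|\cN_j(f)-\cN_j^*(f)|\le Cj^{-3}\|f\|.
\end{equation}

\begin{lemma}\label{lemlow}
One can choose $C_1$, independently of $j$, so that
\[
\cN_j(f)^2\ge c\|f_j\|^2-Cj^{-4}\|f\|^2,\quad(f\in L^2(\mu)).
\]
\end{lemma}

\begin{proof}
Let $\varphi$ be as in Lemma \ref{lemdec}. For $\lambda\in\bt^N$, the rotation $\theta_{n,i}\mapsto\lambda_i\theta_{n,i}$ preserves the law of $\theta$ and multiplies $X_v$ by $\lambda^v$. So it preserves $V(\theta)$, and averaging over $\lambda$ shows that $\Ex\,V=\cV(\varphi)^2$.

For almost every $\theta$, a uniformly chosen rotation makes the angles $\arg\zeta_{l,i}$, $i<N$, independent and uniform. It therefore moves $\theta$ outside $\Omega$ with probability at most $\sum_l\alpha_l^{N-1}\le C(C_1W)^{-(N-1)/2}$. By Lemma \ref{lemdec},
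\[
\Ex\,\one_{\Omega^c}\Var(X(\varphi)\mid\theta)\le CC_1^{-(N-1)/2}\,\cV(\varphi)^2,
\]
with $C$ independent of $C_1$. Fix $C_1$ so that this factor is at most $1/2$. Since $\Omega$ depends only on $\theta$, we get $\Ex\,\one_\Omega|X(\varphi)|^2\ge\cV(\varphi)^2/2$.

If $w$ is terminal and $|w|>k+W'$, then $D(w)\le-W$ by \eqref{eqt2}, so $Y\le Ce^{-j}$ on $K_w$. Take $\varphi$ equal to $0$ on these cylinders and to $f^*$ elsewhere. By \eqref{eqiso}, $\cV(f^*-\varphi)^2\le\Ex|X(f^*-\varphi)|^2\le Ce^{-j}\|f\|^2$. Hence
\begin{equation}\label{eqlow1}
\Ex\,\one_\Omega|X(f^*)|^2\ge c\,\cV(f^*)^2-Ce^{-j}\|f\|^2 .
\end{equation}

By \eqref{eqvar}, $\cV(f^*)^2$ is at least the sum of $\min_a\int_{K_w}Y|f^*-a|^2d\mu$ over those $w\in\cW(h_{j-1})$ with $|w|\ge k$. Fix such a $w$. By \eqref{eqt1}, the terminal cylinders in $K_w$ are longer than $w$, so \eqref{eqt2} applies to them. Put $g:=f^*-Q_{h_{j-1}}f$, which has mean zero on $K_w$. By Lemma \ref{lemy}(3),
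\begin{align*}
\min_a\int_{K_w}Y|f^*-a|^2d\mu&=\int_{K_w}Y|g|^2d\mu-\frac1{p_wy(w)}\Big|\int_{K_w}(Y-y(w))g\,d\mu\Big|^2\\
&\ge\int_{K_w}Y|g|^2d\mu-Cj^{-4}y(w)\int_{K_w}|f|^2d\mu .
\end{align*}
Let $Y_0$ be the function equal to $y(w_0)$ on $K_{w_0}$, for $w_0\in\cW(h_j)$. The terminal words in $K_w$ end at most $C\sigma$ steps after their prefixes in $\cW(h_j)$, so $Y\ge cY_0$ on $K_w$ by Lemma \ref{lemy}(1). Also $Q_{h_j}g=f_j$. By Jensen's inequality,
\[
\int_{K_w}Y|g|^2d\mu\ge c\int_{K_w}Y_0|f_j|^2d\mu .
\]

Now let $w\in\cW(h_{j-1})$ be arbitrary, and let $w_0\in\cW(h_j)$ extend it. Then $|w_0|-|w|\le8W/H_{\min}+1$. Every integer $k$ within $\sigma$ of $|w_0|-9W/H_{\min}$ is admissible, satisfies $k\le|w|$, and gives $|D(w_0)|\le C\sigma$. So $\sum_{k\le|w|}y(w_0)\ge c\sigma$, while $\sum_ky(w)\le C\sigma$. Summing the last two displays, we obtain
\[
\sigma^{-2}\sum_{h,k}\cV(f^*)^2\ge c\|f_j\|^2-Cj^{-4}\|f\|^2 .
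\]
The lemma follows from this, \eqref{eqlow1} and \eqref{eqNN}.
\end{proof}

\begin{lemma}\label{lemup}
For every $f\in L^2(\mu)$ and $i\ge0$,
\[
\cN_j^*(f_i)\le C\big((1+|i-j|)^{-2}+j^{-2}\one_{\{i\le j\}}\big)\|f_i\|.
\]
\end{lemma}

\begin{proof}
Let $w$ be terminal. If $H(w)\le h_j+3\sigma$, then $Y\le CY_0$ on $K_w$, with $Y_0$ as in the previous proof. Otherwise $Y\le e^{-\sigma}$ there. By Lemma \ref{lemy}(2), $\sum_kY\le C\sigma$ pointwise. So \eqref{eqiso} gives $\cN_j^*(f)\le C\|f\|$ for all $f$, which settles the case where $|i-j|$ is bounded.

If $i\ge j+2$, then $f_i^*$ vanishes on the terminal cylinders of height less than $h_{i-1}$. On the others, $Y\le e^{h-h_{i-1}}\le e^{-3i}$. Hence $\cN_j^*(f_i)\le Ce^{-i}\|f_i\|$.

It remains to treat the case $j-i\ge2C_0+2C_1H_{\max}+4$. Here $f_i^*=f_i$. Let $t=t_l$ be the largest term of the sequence $(t_l)$ with $t\le(j-i)W/(2H_{\max})$. Then $t\le k$ and $2^l\ge c(j-i)$. Put $m:=k-t$. Write $f_i=g+g'$, where $g$ is the part of $f_i$ on the cylinders $w\in\cW(h_i)$ with $|w|\le m$.

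If $w\in\cW(h_i)$ and $|w|>m$, then, since $h_j-h_i\ge(j-i)W$,
\[
D(w)\le H_{\max}-(j-i)W+C_0W+\kappa t\le-W .
\]
So $y(w)\le Ce^{-j}$. By \eqref{eqiso} and Lemma \ref{lemy}(3), $\Ex|X(g')|^2\le Ce^{-j}\|f_i\|^2$.

The function $g$ depends only on the first $m$ digits. By \eqref{eqX},
\[
X(g)=\sum_{|w|=m}\sqrt{p_w}\,\varepsilon(w)g(w)Z(w),\qquad Z(w):=\sum_{|u|=t}\sqrt{p_u\tilde y(wu)}\prod_{n=1}^t\theta_{m+n-1,u_n}.
\]
Both $Z(w)$ and $\Omega_l$ depend only on the $\theta_{n,\cdot}$ with $n\ge m$. Averaging over the other $\theta_{n,\cdot}$ gives
\begin{equation}\label{equp1}
\Ex\,\one_\Omega|X(g)|^2\le\sum_{|w|=m}p_w|g(w)|^2\,\Ex\,\one_{\Omega_l}|Z(w)|^2 .
\end{equation}

Let $M:=\prod_{m\le n<k}\sum_{\nu=1}^N\sqrt{p_\nu}\,\theta_{n,\nu}$. If $|v|=k$ and $\tilde y(v)\ne y(v)$, then $H(v)>h$, so $D(v)\ge W$ and $y(v)\le Ce^{-j}$. Together with Lemma \ref{lemy}(3), this shows that
\begin{align*}
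\Ex\big|Z(w)-\sqrt{y(w)}\,M\big|^2&=\sum_{|u|=t}p_u\big|\sqrt{\tilde y(wu)}-\sqrt{y(w)}\big|^2\\
&\le Cj^{-4}y(w)+Ce^{-j}.
\end{align*}

Next, $|M|^2$ is a probability density. Under it the vectors $\theta_{n,\cdot}$ remain independent, and $\theta_{n,\nu}\overline{\theta_{n,N}}$ has mean $\sqrt{p_\nu p_N}$ for $\nu<N$ and $m\le n<k$. On $\Omega_l$, some $\zeta_{l,\nu}$ differs from $t\sqrt{p_\nu p_N}$ by at least $ct\alpha_l$. Hoeffding's inequality gives
\[
\Ex\,\one_{\Omega_l}|M|^2\le C\exp(-c2^{l/2})\le C(j-i)^{-4}.
\]
Insert the last two estimates in \eqref{equp1}, and use Lemma \ref{lemy}(3) to return from level $m$ to $\cW(h_i)$. We obtain
\[
\Ex\,\one_\Omega|X(f_i)|^2\le C\big((j-i)^{-4}+j^{-4}\big)\sum_{w\in\cW(h_i)}p_wy(w)|f_i(w)|^2+Ce^{-j}\|f_i\|^2 .
\]
Summing over $h$ and $k$ with Lemma \ref{lemy}(2) completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmain}]
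Fix a large $j_0$. We have $\cN_j^*(f)\le\sum_i\cN_j^*(f_i)$, and the matrix in Lemma \ref{lemup} has bounded row and column sums. Schur's test and \eqref{eqNN} give
\[
\sum_{j\ge j_0}\cN_j(f)^2\le C\|f\|^2 .
\]
By Lemma \ref{lemlow},
\[
\sum_{j\ge j_0}\cN_j(f)^2\ge c\|f-Q_{h_{j_0-1}}f\|^2-Cj_0^{-3}\|f\|^2,
\]
with $c$ and $C$ independent of $j_0$.

To detect $Q_{h_{j_0-1}}f$, take $n\ge h_{j_0-1}/H_{\min}$. Let $E'$ be the phase function that has independent uniform phases on the edges $(v,i)$ with $|v|<n$, and phase $1$ on the other edges. Then
\[
\cN_0(f)^2:=p_N^{-n}\,\Ex\Big|\int fE'\,d\mu\Big|^2=p_N^{-n}\sum_{|w|=n}\Big|\int_{K_w}f\,d\mu\Big|^2\ge\|Q_{h_{j_0-1}}f\|^2 .
\]
Put $J:=\{0\}\cup\{j:j\ge j_0\}$. If $j_0$ is large enough, there are constants $0<A\le B<\infty$ with
\[
A\|f\|^2\le\sum_{j\in J}\cN_j(f)^2\le B\|f\|^2,\quad(f\in L^2(\mu)).
\]

We have $\cN_j(f)^2=\langle T_jf,f\rangle$, where $T_j$ is an integral of operators $\overline E\otimes\overline E$ against a finite positive measure. The conjugate of a phase function is a phase function, so $T_j\in\cC$ by Lemma \ref{lemcone}. Approximate $T_j$ within $2^{-j-2}A$ in norm by a finite sum $\sum c_\lambda\,e_\lambda\otimes e_\lambda$. Together these sums give a weighted Fourier frame with bounds $A/2$ and $B+A/2$. By Theorem \ref{thfs}, $\mu$ has a frame spectrum.
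\end{proof}

\section{Cantor Measures with Quadratic Bases}

For $\beta>2$, let $\mu_\beta$ be the law of $\frac12\sum_{k\ge1}\epsilon_k\beta^{-k}$, where the $\epsilon_k$ are independent fair signs. This is the Hausdorff measure on a Cantor set with both ratios equal to $1/\beta$, so the system is not independent. It has no Fourier frame when a power of $\beta$ is an odd integer \cite{DLT26,FSW26}. The next result gives a different family of exceptions, which includes $1+\sqrt2$ and $(3+\sqrt5)/2$. The use of Walsh functions and dominated convergence comes from those two papers. The new point is a cancellation in a long sum of Walsh functions.

\begin{theorem}\label{thquad}
If $\beta>2$ and some power of $\beta$ is a unit in a real quadratic field, then $\mu_\beta$ has no frame spectrum.
\end{theorem}

\begin{proof}
The square of a quadratic unit has norm $1$. If its trace is $T$, then its cube has trace $T^3-3T$, which is even. So there is $m\ge1$ for which $L:=\beta^m+\beta^{-m}$ is an even integer.

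Suppose that $\Lambda$ is a frame spectrum with bounds $A,B$, and fix $n\ge2$. On the compact group
\[
G:=\{x\in(\br/2\pi\bz)^{n+1}:x_{a-1}+x_{a+1}=Lx_a\text{ for }0<a<n\}
\]
define
\[
P_a(x):=\sin x_a\sin x_{a+1}\prod_{b\ne a,a+1}\cos x_b,\qquad P:=\sum_{a=0}^{n-1}P_a .
\]
If $\cos x_a=0$ with $0<a<n$, then $P=P_{a-1}+P_a$. This contains the factor $\sin(x_{a-1}+x_{a+1})=\sin Lx_a$, which is $0$ because $L$ is even. If $\cos x_0=0$ then $P=P_0$, and if $\cos x_n=0$ then $P=P_{n-1}$. So for $\eta>0$, the continuous function
\[
\Psi:=(P^2-P_0^2-P_{n-1}^2-\eta)_+
\]
vanishes near the zeros of $\prod_a\cos x_a$, and also near $0$. In particular $\Psi\le M\prod_a\cos^2x_a$ for some constant $M$.

For $k\ge1$ let $I:=\{k,k+m,\dots,k+nm\}$, and put
\[
x(\lambda):=(\pi\lambda\beta^{-k-am})_{a=0}^n\in G,\qquad w_k(\lambda):=\prod_{l\ge1,\ l\notin I}\cos^2(\pi\lambda\beta^{-l}).
\]
The products $\epsilon_S:=\prod_{l\in S}\epsilon_l$ are orthonormal in $L^2(\mu_\beta)$, and
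\[
\langle\epsilon_S,e_\lambda\rangle=\prod_{l\in S}\big(-i\sin(\pi\lambda\beta^{-l})\big)\prod_{l\notin S}\cos(\pi\lambda\beta^{-l}).
\]
Summing the upper frame inequality over $S\subset I$ gives $\sum_\lambda w_k(\lambda)\le2^{n+1}B$. Now apply the lower inequality to $\sum_{a<n}\epsilon_{k+am}\epsilon_{k+(a+1)m}$, and the upper inequality to its first and last terms. We get
\[
An\le\sum_{\lambda\in\Lambda}w_k(\lambda)P(x(\lambda))^2\le2B+2^{n+1}B\eta+\sum_{\lambda\in\Lambda}w_k(\lambda)\Psi(x(\lambda)).
\]
Each term of the last sum tends to $0$ as $k\to\infty$, and it is at most $M|\langle1,e_\lambda\rangle|^2$, which is summable. Letting $k\to\infty$ and then $\eta\to0$ gives $An\le2B$. This is false for large $n$.
\end{proof}

We end by noting what Theorem \ref{thmain} leaves open. It does not apply to algebraic ratios, and so it does not decide the two examples of \cite{MW26}, one of which has ratios $1/2$ and $1/3$. The construction of the frame of phase functions works for any probabilities, but Lemma \ref{lemcone} uses $p_i=r_i^s$, so other self-similar measures on $K$ are not covered. We also do not know whether the measures in Theorem \ref{thmain} have Riesz bases of exponentials.

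\end{document}
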